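\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmIntro}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{qstIntro}{Question}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\Ha}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\baselineskip=17pt

\title[A dichotomy for operator constraint satisfaction]
{A dichotomy for operator constraint satisfaction}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For every integer $d\geq 2$, we embed every finitely presented group in the solution group of a linear system modulo $d$, in such a way that homomorphisms onto finite groups extend to finite overgroups. It follows that the existence of an operator solution of a linear system modulo $d$ is undecidable, whether the solution is required to be finite-dimensional, approximate or arbitrary.

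We deduce a dichotomy for constraint satisfaction by operators over any finite domain, when commutation constraints are available. Templates of bounded width give problems solvable in polynomial time, and all other templates give undecidable problems.

Finally, we show that the elements of order dividing $d$ in Hall's universal group $\Ha$, subject only to the relations among commuting elements, present the group $\Ha^{d-1}$.
\end{abstract}

\maketitle

\section{Introduction}

Operator solutions of linear systems are a basic source of quantum nonlocality. A system of linear equations modulo $d$ is written multiplicatively, and its variables are replaced by unitary operators of order dividing $d$. Two operators have to commute only when they occur in a common equation. The Mermin--Peres square \cite{Mermin,Peres} is a system modulo $2$ with a solution in dimension four and no classical solution. Slofstra \cite{Slo20,Slo19} proved that every finitely presented group embeds in the solution group of a system modulo $2$, and that the existence of an operator solution modulo $2$ is undecidable, in finite as well as in arbitrary dimension.

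The same relaxation makes sense for every constraint satisfaction problem over a finite domain. For domains with two elements, Atserias, Kolaitis and Severini \cite{AKS} combined Slofstra's work with Post's classification of clones to answer the following question affirmatively.

\begin{qstIntro}
Is the operator version of every constraint satisfaction problem over a finite domain either solvable in polynomial time or undecidable?
\end{qstIntro}

Here, as in \cite{AKS}, the full binary relation is included among the constraints. It has no effect on classical solutions, and it allows an instance to require that two variables commute.

Bulatov and \v{Z}ivn\'y \cite{BZ} showed that a problem of bounded width gains nothing from operators, and that every other problem simulates linear equations modulo some prime. The question therefore comes down to linear systems modulo an odd prime, about which much less is known. Qassim and Wallman \cite{QW} showed that Pauli operators give no advantage for odd moduli. Slofstra and Zhang \cite{SZ} used small cancellation to find systems with no classical solution and with an operator solution of possibly infinite dimension. Finite-dimensional examples were found only recently, by van Dobben de Bruyn, van Dobben de Bruyn and Zeman \cite{DDZ} and by Frembs \cite{Frembs}. To our knowledge, neither an embedding theorem nor an undecidability theorem was known for any odd modulus.

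We first prove an embedding theorem for all moduli which also controls finite quotients. We write $\Gamma(S)$ for the solution group of a system $S$, and $J$ for its distinguished central element.

\begin{thmIntro}\label{intro:embedding}
Let $d\geq 2$, let $G$ be a finitely presented group, and let $g_0\in G$ be central with $g_0^d=1$. There are a linear system $S$ modulo $d$ and an embedding $G\hookrightarrow\Gamma(S)$ sending $g_0$ to $J$, such that every homomorphism from $G$ onto a finite group $Q$ extends to a homomorphism from $\Gamma(S)$ to a finite overgroup of $Q$.
\end{thmIntro}

The difficulty for $d>2$ comes from a symmetry. If a linear system forces a relation among its variables, then it forces the same relation among their $t$-th powers, for every $t$. We overcome this with the method that Sklinos and Song \cite{SS} used to realize the random graph as a Cayley graph of Hall's universal group $\Ha$. They impose equations over a finite group as small cancellation relators over a free product, and return to a finite group by the residual finiteness theorem of Martin and Steenbock \cite{MS}. Their equations prescribe the orders of finitely many products. Ours prescribe, independently of one another, the $d-1$ values $W(x^t,y^t,z^t)$ of one fixed word at elements $x,y,z$ of order dividing $d$. This turns an arbitrary presentation into one whose relations are compatible with taking powers. We then show that every such relation can be forced by linear equations at the cost of passing to a wreath product.

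\begin{thmIntro}\label{intro:undecidable}
For every $d\geq 2$, the linear systems modulo $d$ with a finite-dimensional solution are recursively inseparable from those with no operator solution. Moreover, some linear system modulo $d$ has an approximate solution and no finite-dimensional solution.
\end{thmIntro}

The first assertion gives undecidability for every notion of solution that lies between finite-dimensional and arbitrary operator solutions. The second extends Slofstra's non-closure theorem \cite{Slo19} to all moduli. We can now answer the question. The first alternative below is due to Bulatov and \v{Z}ivn\'y.

\begin{thmIntro}\label{intro:dichotomy}
Let $\mathbf A$ be a finite template containing the full binary relation. If $\mathbf A$ has bounded width, then the existence of a finite-dimensional, approximate or arbitrary operator solution is decidable in polynomial time. Otherwise, all three problems are undecidable.
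\end{thmIntro}

Finally, our constructions show that inside $\Ha$ the power symmetry is the only obstruction to forcing a relation.

\begin{thmIntro}\label{intro:Hall}
The group generated by symbols $[x]$, for $x\in\Ha$ with $x^d=1$, subject to the relations $[x][y]=[xy]$ for commuting $x$ and $y$, is isomorphic to $\Ha^{d-1}$.
\end{thmIntro}

\section{Preliminaries}

Throughout, $d\geq 2$ is an integer and $\omega=e^{2\pi i/d}$.

\subsection{Solution groups}

A \emph{linear system} modulo $d$ consists of finitely many variables and finitely many equations
\[
x_1^{k_1}\cdots x_r^{k_r}=J^b,
\]
where $x_1,\ldots,x_r$ are distinct variables, $k_1,\ldots,k_r$ are nonzero elements of $\Z/d$, and $b\in\Z/d$. We abbreviate $xyz^{-1}=J^0$ to $xy=z$.

\begin{defn}[Solution group {\cite{CLS}}]
The \emph{solution group} $\Gamma(S)$ of a linear system $S$ is generated by $J$ and the variables of $S$. Its relations say that $J$ is central, that the $d$-th power of every generator is trivial, that variables occurring in a common equation commute, and that the equations hold.
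\end{defn}

A \emph{solution of $S$ in a group $Q$} is a homomorphism $\Gamma(S)\to Q$. An \emph{operator solution} is a unitary representation of $\Gamma(S)$ on a nonzero Hilbert space in which $J$ acts as the scalar $\omega$. It is \emph{classical} if the space has dimension one. It is \emph{approximate} if it takes values in a tracial ultraproduct of matrix algebras. In particular, finite-dimensional solutions are approximate.

We use the following standard properties of sofic groups \cite{ES}. Amenable groups are sofic, and soficity passes to subgroups, arbitrary direct products, and extensions with amenable quotient. A countable sofic group has a unitary representation in a tracial ultraproduct of matrix algebras in which all nonidentity elements have trace zero.

The next lemma is well known; see \cite{CLS,Slo19} for $d=2$.

\begin{lemma}\label{lem:solutions}
Let $S$ be a linear system modulo $d$.
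\begin{enumerate}
\item If $S$ has a solution in a group $Q$ in which $J$ has order $d$, then $S$ has an operator solution. It can be taken finite-dimensional if $Q$ is finite, and approximate if $Q$ is sofic.
\item If $S$ has an operator solution, then $J$ has order $d$ in $\Gamma(S)$. If $S$ has a finite-dimensional solution, then $J$ has order $d$ in a finite quotient of $\Gamma(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), replace $Q$ by the image of $\Gamma(S)$. Let $\pi$ be its regular representation or, in the sofic case, a representation in an ultraproduct $M$ as above. The projection
\[
e=\frac1d\sum_{k=0}^{d-1}\omega^{-k}\pi(J)^k
\]
has normalized trace $1/d$ and commutes with $\pi(Q)$, and $J$ acts as $\omega$ on its range. Restricting to this range gives an operator solution. In the sofic case $e$ lifts to a sequence of projections, so $eMe$ is again a tracial ultraproduct of matrix algebras.

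The first assertion of (2) holds because $\omega$ has order $d$. The second follows from Mal'cev's theorem that finitely generated linear groups are residually finite.
\end{proof}

\subsection{Small cancellation and residual finiteness}

We follow \cite[Chapter V, Section 9]{LS}. The length $|g|$ of an element of a free product is its number of syllables. Let $R$ be a set of cyclically reduced elements of length at least two. Its \emph{symmetrization} $\overline R$ consists of the weakly cyclically reduced conjugates of the elements of $R\cup R^{-1}$. These are the elements with normal form
\begin{equation}\label{eq:symmetrized}
a\,s_2\cdots s_L\,b,
\end{equation}
where $s_1\cdots s_L$ is a cyclic permutation of an element of $R\cup R^{-1}$, the elements $a\neq 1$ and $b$ lie in the factor of $s_1$, and $ba=s_1$. The syllable $b$ is absent when it is trivial.

A \emph{piece} is an element $p$ such that two distinct members of $\overline R$ factor as $pu_1$ and $pu_2$ without cancellation, although the two syllables at the junction may merge. Those two members then agree in their first $|p|-1$ syllables. The condition $C'(1/6)$ holds whenever every piece is shorter than one sixth of the shortest member of $\overline R$.

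\begin{thm}\label{thm:small-cancellation}
Let $P$ be a free product of finitely many groups. Let $R\subseteq P$ be a finite set of cyclically reduced elements of length greater than $6$ such that $\overline R$ satisfies $C'(1/6)$.
\begin{enumerate}
\item Every free factor embeds in $P/\langle\!\langle R\rangle\!\rangle$ \textup{\cite[Chapter V, Corollary 9.4]{LS}}.
\item If the free factors are finite, then $P/\langle\!\langle R\rangle\!\rangle$ is residually finite \textup{(Martin and Steenbock \cite[Theorem 1.4]{MS})}.
\end{enumerate}
\end{thm}

Part (2) rests on a cubulation of the quotient and on Agol's theorem \cite{Agol}.

\subsection{Wreath products}

For groups $Q$ and $D$, let $Q\wr D=Q^D\rtimes D$ be the unrestricted wreath product. Thus $Q^D$ is the group of all functions $D\to Q$, and
\[
(ufu^{-1})(v)=f(u^{-1}v)\qquad(u,v\in D,\ f\in Q^D).
\]
We identify $Q$ with the subgroup of constant functions. Then $Q$ commutes with $D$, and the center of $Q$ is central in $Q\wr D$. The following classical observation is a group-theoretic form of Fell's absorption principle.

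\begin{lemma}\label{lem:absorption}
Let $R\leq D$, and let $\varepsilon\colon R\to Q$ be a homomorphism. There is $f\in Q^D$ such that $frf^{-1}=\varepsilon(r)r$ for every $r\in R$.
\end{lemma}

\begin{proof}
Choose representatives $v_0$ for the cosets $Rv_0$ and put $f(rv_0)=\varepsilon(r)$. Then $f(r^{-1}v)=\varepsilon(r)^{-1}f(v)$ for all $r\in R$ and $v\in D$. Hence the function $frf^{-1}r^{-1}$ takes the value $f(v)f(r^{-1}v)^{-1}=\varepsilon(r)$ at every $v$.
\end{proof}

\section{Embeddings into solution groups}

This section contains the proof of Theorem~\ref{intro:embedding}. We begin with the symmetry that prevents us from using the generators of a given group as variables.

\begin{fact}\label{fact:powers}
For every integer $t$, raising $J$ and all the variables to the power $t$ defines an endomorphism of $\Gamma(S)$. In particular, if $d$ is odd and two variables satisfy $[x,y]=J$ in $\Gamma(S)$, then $J=1$.
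\end{fact}

\begin{proof}
The variables in an equation commute, so the substitution preserves every defining relation. If $[x,y]=J$, then $[x^{-1},y^{-1}]=J$ because $J$ is central. The endomorphism with $t=-1$ gives $[x^{-1},y^{-1}]=J^{-1}$. Thus $J^2=1$.
\end{proof}

We will therefore represent generators by long words in the variables. Put
\[
W(x,y,z)=(xy)z\,(xy)^2z\,(xy)^3z\cdots(xy)^{100}z.
\]
This word has $10200$ letters. The proof of the next lemma follows the construction of finite overgroups in \cite[Section 3]{SS}.

\begin{lemma}\label{lem:word}
Let $A$ be a group, and let $u_1,\ldots,u_{d-1}\in A$. There are an overgroup $E$ of $A$ and elements $x,y,z\in E$ such that $x^d=y^d=z^d=1$ and
\[
W(x^t,y^t,z^t)=u_t\qquad(1\leq t\leq d-1).
\]
If $A$ is finite, then $E$ can be taken finite.
\end{lemma}

\begin{proof}
Let $P=A*\langle x\rangle*\langle y\rangle*\langle z\rangle$, where $x,y,z$ have order $d$, and let $R$ consist of the elements
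\[
r_t=u_t^{-1}W(x^t,y^t,z^t)\qquad(1\leq t\leq d-1).
\]
Each $r_t$ is cyclically reduced, of length $10200$ if $u_t=1$ and $10201$ otherwise. We check that $\overline R$ satisfies $C'(1/6)$.

Read the $2(d-1)$ elements $r_t^{\pm1}$ as cyclic words. A \emph{marker} is a string of syllables that runs from one $\langle z\rangle$-syllable to the next, inclusive, and contains no syllable from $A$. The markers of $r_t$ and of $r_t^{-1}$ have the respective forms
\[
z^t(x^ty^t)^iz^t\qquad\text{and}\qquad z^{-t}(y^{-t}x^{-t})^iz^{-t}.
\]
The factor containing the second syllable distinguishes the two forms. The first syllable then determines $t$, and the length determines $i$. Thus each marker occurs in only one of the cyclic words, and at only one position.

The positions of successive $\langle z\rangle$-syllables differ by at most $201$. Any $603$ consecutive syllables therefore contain three successive $\langle z\rangle$-syllables. At most one of the two strings between them contains a syllable from $A$, so at least one is a marker.

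Suppose that some piece has length at least $605$. Then two distinct elements of the form \eqref{eq:symmetrized} agree in their first $604$ syllables. The common string $s_2\cdots s_{604}$ contains a marker, so both elements come from the same cyclic permutation $s_1\cdots s_L$. They have the same first syllable $a$, and hence the same $b=s_1a^{-1}$. So they are equal, a contradiction. Every piece therefore has length at most $604<10200/6$.

By Theorem~\ref{thm:small-cancellation}(1), the group $E=P/\langle\!\langle R\rangle\!\rangle$ contains $A$. If $A$ is finite, then Theorem~\ref{thm:small-cancellation}(2) allows us to replace $E$ by a finite quotient in which $A$ still embeds.
\end{proof}

Since $J$ has to remain central, we need a version of this lemma that preserves the center. For a sextuple $\bar x=(x_1,\ldots,x_6)$, write $\bar x^t=(x_1^t,\ldots,x_6^t)$ and
\[
V(\bar x)=W(x_1,x_2,x_3)\,W(x_4,x_5,x_6)^{-1}.
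\]

\begin{cor}\label{cor:word}
Let $Q$ be a group, and let $q_1,\ldots,q_{d-1}\in Q$. There are a group $E$ and a sextuple $\bar x$ of elements of order dividing $d$ in $Q\wr E$ such that
\[
V(\bar x^t)=q_t\qquad(1\leq t\leq d-1).
\]
If $\langle q_1,\ldots,q_{d-1}\rangle$ is finite, then $E$ can be taken finite.
\end{cor}

\begin{proof}
Take an isomorphism $\varepsilon\colon A\to\langle q_1,\ldots,q_{d-1}\rangle$ from a separate copy $A$, and put $u_t=\varepsilon^{-1}(q_t)$. Let $E$ and $x,y,z$ be given by Lemma~\ref{lem:word}. By Lemma~\ref{lem:absorption}, there is $f\in Q^E$ with $fu_tf^{-1}=q_tu_t$ for every $t$. For
\[
\bar x=(fxf^{-1},\,fyf^{-1},\,fzf^{-1},\,x,\,y,\,z)
\]
we get $V(\bar x^t)=(fu_tf^{-1})u_t^{-1}=q_t$.
\end{proof}

We next show how to force a relation. Let $\bar s=(s_1,\ldots,s_n)$ be a list of variables, with $n\geq 2$ and repetitions allowed. The system $\Sigma(\bar s)$ has additional variables $a_j,b_j,r_j,e_{ij}$ for $1\leq i,j\leq n$. Its equations are
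\begin{equation}\label{eq:gadget}
s_ir_j=e_{ij},\qquad a_{j-1}r_j=a_j,\qquad b_{j-1}e_{jj}=b_j,
\end{equation}
where $a_0$ and $b_0$ stand for $a_n$ and $b_n$. The two cycles of equations resemble Slofstra's wagon wheel \cite{Slo20}. The connection between such a cycle and the relations \eqref{eq:powers} below comes from the presentations of Bestvina--Brady groups by Dicks and Leary \cite{DL}.

\begin{lemma}\label{lem:gadget}
Let $\bar s$ be as above.
\begin{enumerate}
\item Every solution of $\Sigma(\bar s)$ in a group satisfies $s_1\cdots s_n=1$.
\item Suppose that $J$ and the variables of $\bar s$ are given values of order dividing $d$ in a group $Q$, with $J$ central, and that
\begin{equation}\label{eq:powers}
s_1^ts_2^t\cdots s_n^t=1\qquad(1\leq t\leq d-1).
\end{equation}
Then these values extend to a solution of $\Sigma(\bar s)$ in $Q\wr D$, where $D\cong Q\wr C_d$.
\end{enumerate}
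\end{lemma}

\begin{proof}
For (1), the second and third families of equations give $r_1\cdots r_n=1$ and $e_{11}\cdots e_{nn}=1$. By the first family, every $s_i$ commutes with every $r_j$. Hence
\[
1=e_{11}\cdots e_{nn}=(s_1\cdots s_n)(r_1\cdots r_n)=s_1\cdots s_n.
\]

For (2), let $Q'$ be a separate copy of $Q$, and let $s_j'\in Q'$ correspond to $s_j$. Put $D=Q'\wr\langle\sigma\rangle$, where $\sigma$ has order $d$. Define functions $h_j\colon\langle\sigma\rangle\to Q'$ by $h_j(\sigma^t)=(s_j')^t$. The function $h_j\sigma h_j^{-1}\sigma^{-1}$ has constant value $s_j'$, so
\[
h_j\sigma h_j^{-1}=s_j'\sigma=\sigma s_j'.
\]
Let $p_0=1$ and $p_j=h_1\cdots h_j$. Condition \eqref{eq:powers} says that $p_n=1$. Put
\[
a_j=p_j\sigma p_j^{-1},\qquad r_j=p_{j-1}s_j'p_{j-1}^{-1}.
\]
Then $a_0=a_n$. The triple $(a_{j-1},r_j,a_j)$ is the conjugate of $(\sigma,s_j',\sigma s_j')$ by $p_{j-1}$. Its entries therefore commute, have order dividing $d$, and satisfy $a_{j-1}r_j=a_j$.

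We now work in $Q\wr D$. The elements $s_i\in Q$ commute with the elements $r_j\in D$, so we may put $e_{ij}=s_ir_j$. Each $r_j$ is a function $\langle\sigma\rangle\to Q'$ whose value at the identity is $s_j'$. Evaluation at the identity thus gives a homomorphism
\[
\langle r_1,\ldots,r_n\rangle\longrightarrow Q,\qquad r_j\longmapsto s_j.
\]
By Lemma~\ref{lem:absorption}, there is $f\in Q^D$ with $fr_jf^{-1}=s_jr_j=e_{jj}$ for every $j$. Put $b_j=fa_jf^{-1}$. Then $(b_{j-1},e_{jj},b_j)$ is the conjugate of $(a_{j-1},r_j,a_j)$ by $f$, which gives the last family of equations and its commutation relations. Finally, $J$ is central in $Q\wr D$.
\end{proof}

We can now prove a more precise form of Theorem~\ref{intro:embedding}.

\begin{thm}\label{thm:embedding}
Let $G=\langle g_0,\ldots,g_m\mid\rho_1,\ldots,\rho_\ell\rangle$, where $g_0$ is central and $g_0^d=1$. From the presentation one can compute a linear system $S$ modulo $d$, with at most three variables in each equation, and a homomorphism $\iota\colon G\to\Gamma(S)$ with $\iota(g_0)=J$, having the following property. For every surjective homomorphism $\varphi\colon G\to Q$, there are an overgroup $Q^*$ of $Q$ and a homomorphism $\psi\colon\Gamma(S)\to Q^*$ with $\psi\circ\iota=\varphi$. Moreover,
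\begin{enumerate}
\item if $Q$ is finite, then $Q^*$ is finite;
\item if $Q$ is amenable and each $\varphi(g_i)$ has finite order, then $Q^*$ is sofic.
\end{enumerate}
In particular, $\iota$ is injective.
\end{thm}

\begin{proof}
Take disjoint sextuples of variables $\bar x_0,\ldots,\bar x_m$, and one more variable $v$ with the equation $v=J$. Consider the words
\begin{equation}\label{eq:words}
V(\bar x_0)v^{-1}\qquad\text{and}\qquad
\rho_k\bigl(V(\bar x_0),\ldots,V(\bar x_m)\bigr)\quad(1\leq k\leq\ell).
\end{equation}
We may assume that no $\rho_k$ is empty. Replace each inverse letter $x^{-1}$ by $d-1$ copies of $x$, so that each word becomes a list $\bar s$ of variables. To obtain $S$, add the system $\Sigma(\bar s)$ for each of these lists, using new additional variables each time. By Lemma~\ref{lem:gadget}(1), the words \eqref{eq:words} are trivial in $\Gamma(S)$. Hence $\iota(g_i)=V(\bar x_i)$ defines a homomorphism with $\iota(g_0)=J$.

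Now let $\varphi\colon G\to Q$ be surjective, and put $\zeta=\varphi(g_0)$. We enlarge $Q$ in three steps, keeping $\zeta$ central.

First, let $N$ be the kernel of the homomorphism
\[
\langle\zeta\rangle^{d-1}\longrightarrow\langle\zeta\rangle,\qquad
(z_1,\ldots,z_{d-1})\longmapsto z_1z_2^2\cdots z_{d-1}^{d-1},
\]
and put $Q_1=Q^{d-1}/N$. The first factor meets $N$ trivially, and we identify it with $Q$. Let $\varphi_t\colon G\to Q_1$ be $\varphi$ followed by the map of the $t$-th factor into $Q_1$. Then $\varphi_1=\varphi$, and the definition of $N$ gives
\[
\varphi_t(g_0)=\zeta^t\qquad(1\leq t\leq d-1).
\]

Second, apply Corollary~\ref{cor:word} successively for $i=0,\ldots,m$. We obtain an iterated wreath product $Q_2\geq Q_1$ and values of order dividing $d$ for the sextuples $\bar x_i$ such that
\[
V(\bar x_i^t)=\varphi_t(g_i)\qquad(0\leq i\leq m,\ 1\leq t\leq d-1).
\]
Give $v$ and $J$ the value $\zeta$. When all these values are replaced by their $t$-th powers, the words \eqref{eq:words} evaluate to $\varphi_t(g_0)\zeta^{-t}=1$ and $\varphi_t(\rho_k)=1$. Thus each of our lists satisfies \eqref{eq:powers}.

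Third, put $Q^*=Q_2\wr D$ with $D\cong Q_2\wr C_d$. By Lemma~\ref{lem:gadget}(2), the chosen values extend to a solution of each $\Sigma(\bar s)$ in $Q^*$. The additional variables of these systems are disjoint, so we obtain a homomorphism $\psi\colon\Gamma(S)\to Q^*$. It satisfies $\psi(\iota(g_i))=\varphi_1(g_i)=\varphi(g_i)$.

If $Q$ is finite, then all three steps produce finite groups. Suppose that $Q$ is amenable and each $\varphi(g_i)$ has finite order. Then $Q_1$ is amenable. For fixed $i$, the elements $\varphi_t(g_i)$ commute and have finite order, so they generate a finite group. The groups $E$ used in the second step can therefore be taken finite. Hence $Q_2$ and $D$ are amenable, and $Q^*=Q_2^D\rtimes D$ is sofic.

Taking $\varphi$ to be the identity of $G$ shows that $\iota$ is injective.
\end{proof}

\section{Undecidability and approximation}

To apply the embedding theorem, we need groups in which the survival of a central element records the information we want. For a nonempty set $X$, let $H(X)$ be the Heisenberg group modulo $d$ with generators $\zeta$ and $c_x,c_x'$ for $x\in X$. The generators have order $d$, we have $[c_x,c_x']=\zeta$, and all other pairs of generators commute. This group is nilpotent, and it is finite when $X$ is finite. A group acting on $X$ acts on $H(X)$ by permuting the indices and fixing $\zeta$.

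\begin{lemma}\label{lem:reduction}
From a finite presentation of a group $G$ and a word $w$ in its generators, one can compute a linear system $S_w$ modulo $d$, with at most three variables in each equation, such that
\begin{enumerate}
\item $S_w$ has an operator solution if and only if $w\neq 1$ in $G$;
\item if $w$ is nontrivial in a finite quotient of $G$, then $S_w$ has a finite-dimensional solution.
\end{enumerate}
\end{lemma}

\begin{proof}
Form $G^+$ by adjoining to $G$ generators $c,c',g_0$, with relations saying that $g_0$ is central and that
\[
g_0^d=1,\qquad [c,c']=g_0,\qquad [wcw^{-1},c']=1.
\]
Let $S_w$ be the system given by Theorem~\ref{thm:embedding} for $G^+$. If $w=1$ in $G$, then $g_0=1$ in $G^+$. Hence $J=1$ in $\Gamma(S_w)$, and there is no operator solution.

Suppose that $w$ is nontrivial in a quotient $K$ of $G$, and let $K$ act on itself by left multiplication. The quotient map extends to a homomorphism
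\[
G^+\longrightarrow H(K)\rtimes K,\qquad c\mapsto c_1,\quad c'\mapsto c_1',\quad g_0\mapsto\zeta,
\]
since $wcw^{-1}$ is sent to $c_w$, which commutes with $c_1'$. Theorem~\ref{thm:embedding}, applied to the image, gives a solution of $S_w$ in a group in which $J$ has order $d$. This group is finite if $K$ is. Lemma~\ref{lem:solutions} completes the proof.
\end{proof}

Finitely presented residually finite groups have solvable word problem, but there is no common bound on its complexity.

\begin{thm}[Kharlampovich, Myasnikov and Sapir {\cite{KMS}}]\label{thm:KMS}
For every recursive function $f$, there is a finitely presented residually finite group whose word problem cannot be solved in time $O(f(n))$.
\end{thm}

\begin{thm}\label{thm:inseparable}
No recursive set of linear systems modulo $d$ contains all systems with a finite-dimensional solution and omits all systems with no operator solution. This remains true for systems with at most three variables in each equation.
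\end{thm}

\begin{proof}
Suppose that such a set exists. Consider the algorithm that takes a finite presentation and a word $w$, and tests whether $S_w$ belongs to the set. It halts on every input, so its maximal running time $T(n)$ on inputs of length at most $n$ is a recursive function.

Fix a finite presentation of a residually finite group. By Lemma~\ref{lem:reduction}, the algorithm accepts $w$ exactly when $w\neq 1$. It therefore solves the word problem in time $O(T(n^2)+n)$. Since $T$ does not depend on the group, this contradicts Theorem~\ref{thm:KMS}.
\end{proof}

\begin{rmk}
The existence of an arbitrary operator solution is $\Pi^0_1$-complete. Indeed, by Lemma~\ref{lem:solutions} there is no such solution exactly when $J^k=1$ in $\Gamma(S)$ for some $0<k<d$, which is a recursively enumerable condition. Hardness follows from Lemma~\ref{lem:reduction}(1) and the $\Sigma^0_1$-completeness of the word problem for finite presentations.
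\end{rmk}

Theorem~\ref{thm:embedding} also separates the notions of solution. Apply it to the finite group $H(X)$, where $X$ is a single point, with $g_0=\zeta$. The resulting system has a finite-dimensional solution. It has no classical solution because $J$ is a commutator, and this recovers the existence of the examples found in \cite{DDZ,Frembs}. The next separation completes the proof of Theorem~\ref{intro:undecidable}. As in \cite{Slo19}, it uses an element that is conjugate to its square.

\begin{thm}\label{thm:nonclosure}
There is a linear system modulo $d$, with at most three variables in each equation, that has an approximate solution and no finite-dimensional solution.
\end{thm}

\begin{proof}
Let $G$ have generators $g_0,g_1,\ldots,g_4,c,c'$, and write $a=g_1g_2$ and $b=g_3g_4$. The relations say that $g_0$ is central, that $g_0^d=1$, and that
\[
bab^{-1}=a^2,\qquad [a^2,c]=1,\qquad [c,c']=g_0,\qquad [aca^{-1},c']=1.
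\]
Let $S$ be the system given by Theorem~\ref{thm:embedding}.

In a finite quotient of $G$, the elements $a$ and $a^2$ have the same order, so $a$ is a power of $a^2$. Then $a$ commutes with $c$, and $g_0=1$. Thus $J$ is trivial in every finite quotient of $\Gamma(S)$, and $S$ has no finite-dimensional solution.

Now send $g_1,\ldots,g_4$ to the affine involutions of $\mathbb R^2$ that map $(\xi,\eta)$ to
\[
(1-\xi,-\eta),\qquad(-\xi,-\eta),\qquad(2\eta,\xi/2),\qquad(\eta,\xi),
\]
respectively. Their linear parts are monomial, so they generate a solvable group $K$. In $K$, the element $a$ is translation by $(1,0)$ and $b$ is the map $(\xi,\eta)\mapsto(2\xi,\eta/2)$, so $bab^{-1}=a^2$. The base point $o$ of $X=K/\langle a^2\rangle$ is fixed by $a^2$ and moved by $a$. Sending $c,c',g_0$ to $c_o,c_o',\zeta$ therefore defines a homomorphism $G\to H(X)\rtimes K$. Its image is solvable, and every generator has an image of finite order. By Theorem~\ref{thm:embedding}(2) and Lemma~\ref{lem:solutions}, the system $S$ has an approximate solution.
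\end{proof}

\section{Constraint satisfaction}

A \emph{template} $\mathbf A$ is a finite set $A$ with finitely many relations. An \emph{instance} consists of finitely many variables and finitely many constraints $R(v_1,\ldots,v_r)$, where $R$ is a relation of $\mathbf A$.

An \emph{operator solution} assigns to each variable $v$ a family $(P_v(a))_{a\in A}$ of orthogonal projections with sum $1$ on a common nonzero Hilbert space. For each constraint $R(v_1,\ldots,v_r)$, the projections of $v_1,\ldots,v_r$ must commute and satisfy
\[
P_{v_1}(a_1)\cdots P_{v_r}(a_r)=0\qquad\text{whenever }(a_1,\ldots,a_r)\notin R.
\]
By the spectral theorem, this agrees with the definitions in \cite{AKS,BZ} and, for linear systems, with ours. Classical, finite-dimensional and approximate solutions are defined as before.

A template has \emph{bounded width} if classical solvability of its instances is decided by local consistency checking of some fixed width. In particular, it is then decidable in polynomial time. We use two known results.

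\begin{thm}[Bulatov and \v{Z}ivn\'y {\cite{BZ}}]\label{thm:BZ}
If $\mathbf A$ has bounded width, then every instance with an operator solution has a classical solution.
\end{thm}

The second is the bounded width theorem of Barto and Kozik \cite{BK}, expressed in terms of primitive positive constructions as in \cite{BKW}. A formula is \emph{primitive positive} if it is an existentially quantified conjunction of constraints and equalities.

\begin{thm}[{\cite{BK,BKW}}]\label{thm:BK}
If $\mathbf A$ does not have bounded width, then there are a prime $p$, an integer $k\geq 1$, and maps $\alpha\colon\Z/p\to A^k$ and $\beta\colon A^k\to\Z/p$ with the following property. Whenever $L\subseteq(\Z/p)^r$ is the solution set of a linear equation in $r\leq 3$ variables, some primitive positive formula over $\mathbf A$ defines a set $L^*\subseteq(A^k)^r$ such that $\alpha(L)\subseteq L^*$ and $\beta(L^*)\subseteq L$.
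\end{thm}

We now prove Theorem~\ref{intro:dichotomy}. The reduction is of the kind used in \cite{AKS,BZ}, and we include it to show that it preserves all the notions of solution at once.

\begin{thm}\label{thm:dichotomy}
Let $\mathbf A$ be a template having $A^2$ among its relations.
\begin{enumerate}
\item If $\mathbf A$ has bounded width, then classical, finite-dimensional, approximate and operator solvability coincide and are decidable in polynomial time.
\item Otherwise, the instances with a finite-dimensional solution are recursively inseparable from those with no operator solution. Moreover, some instance has an approximate solution and no finite-dimensional solution.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) follows from Theorem~\ref{thm:BZ}. For (2), take $p,k,\alpha,\beta$ from Theorem~\ref{thm:BK} and put $d=p$. Let $S$ be a linear system modulo $p$ with at most three variables in each equation. We may assume that every variable occurs in some equation.

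We construct an instance $I$. For each variable $x$ of $S$, introduce variables $x^{(1)},\ldots,x^{(k)}$. For each equation, with solution set $L$, add the conjuncts of the formula defining $L^*$, with new variables in place of the quantified ones. The free and the new variables of this formula form the \emph{block} of the equation. Impose the relation $A^2$ on every pair of variables in a common block. An equality $u=v$ says precisely that $P_u=P_v$, so equalities can be removed at the end by identifying variables.

Suppose that $S$ has an operator solution. The operators in an equation have joint spectral projections $E_\xi$, indexed by $\xi\in L$, with sum $1$. For each $\xi\in L$, choose a satisfying assignment $h_\xi$ of the block that extends $\alpha(\xi)$. For $u$ in the block, put
\[
P_u(a)=\sum_{\xi\in L,\ h_\xi(u)=a}E_\xi.
\]
If $u=x^{(i)}$, this is the sum of the spectral projections of $x$ for the eigenvalues $\omega^c$ with $\alpha(c)_i=a$, so it does not depend on the equation. The projections of a block commute and satisfy its constraints. We have obtained an operator solution of $I$.

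Conversely, given an operator solution of $I$, assign to $x$ the unitary
\[
\sum_{\bar a\in A^k}\omega^{\beta(\bar a)}P_{x^{(1)}}(a_1)\cdots P_{x^{(k)}}(a_k).
\]
The projections of a block generate a finite-dimensional commutative algebra, which contains the unitaries of the corresponding equation. Each minimal projection of this algebra determines a satisfying assignment of the block, and hence an element of $L^*$. Since $\beta(L^*)\subseteq L$, the equation holds on the range of each minimal projection. We have obtained an operator solution of $S$.

In both directions, the new operators lie in the $*$-algebra generated by the old ones. Thus $S$ and $I$ have solutions of exactly the same kinds. Since $I$ is computable from $S$, part (2) follows from Theorems~\ref{thm:inseparable} and~\ref{thm:nonclosure}.
\end{proof}

\begin{rmk}
The relation $A^2$ is used only to make the projections of a block commute. We do not claim a dichotomy for templates without it.
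\end{rmk}

\section{Hall's universal group}

Hall's universal group $\Ha$ is countable and locally finite, and every finite overgroup of a finite subgroup $F\leq\Ha$ embeds in $\Ha$ over $F$ \cite{Hall}. Theorem~\ref{intro:embedding} therefore says that every homomorphism $G\to\Ha$ extends to $\Gamma(S)$.

The systems in \cite{DDZ} have one variable for each element of order dividing $d$ in a suitable finite group. We finish by computing the homogeneous version of this construction for $\Ha$. Let $\Gamma_d(\Ha)$ be generated by symbols $[x]$, for $x\in\Ha$ with $x^d=1$, subject to $[x][y]=[xy]$ whenever $x$ and $y$ commute. These relations imply that $[1]=1$, that $[x]^d=1$, and that the symbols of commuting elements commute.

\begin{thm}
The map $[x]\mapsto(x,x^2,\ldots,x^{d-1})$ defines an isomorphism $\Gamma_d(\Ha)\to\Ha^{d-1}$.
\end{thm}

\begin{proof}
The map respects the relations because $(xy)^t=x^ty^t$ for commuting $x$ and $y$.

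Let $(u_1,\ldots,u_{d-1})\in\Ha^{d-1}$. Its coordinates generate a finite subgroup $A$. Take a finite overgroup $E$ of $A$ and elements $x,y,z$ as in Lemma~\ref{lem:word}, and embed $E$ in $\Ha$ over $A$. Then $W([x],[y],[z])$ is sent to $(u_1,\ldots,u_{d-1})$. This proves surjectivity.

Every element of $\Gamma_d(\Ha)$ can be written as $[s_1]\cdots[s_n]$ with $n\geq 2$. If it lies in the kernel, then $s_1,\ldots,s_n$ satisfy \eqref{eq:powers} in the finite group $Q$ that they generate. By Lemma~\ref{lem:gadget}(2), with $J=1$, these elements extend to a solution of $\Sigma(\bar s)$ in a finite overgroup of $Q$. Embed this overgroup in $\Ha$ over $Q$. Each equation in \eqref{eq:gadget} expresses one value as the product of two commuting values, so replacing every value by its symbol gives a solution of $\Sigma(\bar s)$ in $\Gamma_d(\Ha)$. Lemma~\ref{lem:gadget}(1) now gives $[s_1]\cdots[s_n]=1$.
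\end{proof}

\end{document}
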